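\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Class numbers of non-arithmetic lattices]{Class numbers of non-arithmetic lattices with applications to factorizations of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

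\begin{document}

\begin{abstract}
We prove a finiteness theorem of Borel--Harish-Chandra type for non-arithmetic lattices in $\PU(1,n)$ that have a contracting modular embedding into a product of two balls. It applies to all Teichm\"uller curves with quadratic trace field and to ball quotients of dimension two and three. In genus two we compute the resulting class numbers.

As a corollary, $\PSL_2(\ZZ[\sqrt6])$ is the exact product of a Veech group and a cocompact Fuchsian group, and $\PU(1,2;\ZZ[\zeta_{12}])$ is a finite union of double cosets of two non-arithmetic lattices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to show that non-arithmetic lattices can have finite class numbers, a property one expects only of arithmetic groups.

Non-arithmetic lattices in $\PU(1,n)$ with $n\geq2$ are known in finitely many commensurability classes, all with $n\leq3$ (\cite{DM}, \cite{DPP}, \cite{De}, \cite{Yu}). The main open questions are whether there are infinitely many classes and whether any exist for $n\geq4$. We settle neither, and we construct no new lattice. Our subject is the position of the known lattices, and of the Veech groups that play the same role for $n=1$, inside the arithmetic group of higher rank formed from their Galois conjugates. There they are Zariski dense of infinite index. It turns out that several of them have a \emph{complement}, up to finitely many double cosets.

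\medskip
\paragraph{\textbf{Modular embeddings}}
Let $G=\PU(1,n)$ act on the ball $\BB^n$, and let $\Lambda\subset G\times G$ be a discrete subgroup. We write its elements as $g=(g_1,g_2)$. Call a subgroup $\Gamma\subset\Lambda$ \emph{horizontal} if the first projection maps it isomorphically onto a lattice and there is a holomorphic or antiholomorphic map
\[\varphi:\BB^n\to\BB^n\qquad\text{with}\qquad\varphi(\gamma_1z)=\gamma_2\varphi(z)\quad\text{for all }\gamma\in\Gamma.\]
The basic example is a lattice with a modular embedding, in the sense of Cohen--Wolfart \cite{CW} and Kappes--M\"oller \cite{KM}, that has exactly one other non-compact Galois conjugate. We call $\Gamma$ \emph{strict} if the translation lengths satisfy $\ell(\gamma_2)<\ell(\gamma_1)$ whenever $\ell(\gamma_1)>0$. For $n=1$ this only excludes that $\varphi$ is an isometry.

Exchanging the two factors defines \emph{vertical} subgroups $\Delta\subset\Lambda$. They come with a map $\psi$ such that $\psi(\delta_2w)=\delta_1\psi(w)$. We call $\Delta$ \emph{cocompact} if its second projection is cocompact, and \emph{diagonal} if $\psi$ is an isometry. The groups $\Gamma$ and $\Delta$ preserve the graphs
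\[X=\{(z,\varphi(z))\}\qquad\text{and}\qquad Y=\{(\psi(w),w)\}\]
in $\BB^n\times\BB^n$, which we orient by $z$ and by $w$.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\Lambda$ be horizontal and strict, and let $\Delta\subset\Lambda$ be vertical and cocompact.
\begin{itemize}
\item[i)] \textbf{Intersections.} For every $g\in\Lambda$, the graphs $X$ and $gY$ meet in exactly one point, transversally and with intersection number $+1$.
\item[ii)] \textbf{Stabilizers.} For every $g\in\Lambda$, the group $\Gamma\cap g\Delta g^{-1}$ is finite.
\item[iii)] \textbf{Finiteness.} The set $\Gamma\backslash\Lambda/\Delta$ is finite.
\end{itemize}
\end{theorem}

\paragraph{\textbf{Class numbers}}
We may therefore define the \emph{class number}
\[h(\Gamma,\Delta)=\sum_{g\in\Gamma\backslash\Lambda/\Delta}\frac1{|\Gamma\cap g\Delta g^{-1}|}.\]
The name is explained by the following special case. Let $\cO$ be an order in a real quadratic field $K$ with conjugation $\sigma$. The group $\SL_2(\cO)$ acts by $M\mapsto\gamma M(\gamma^\sigma)^T$ on the set
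\[\mathcal{Q}_N=\Bigl\{M=\begin{pmatrix}a&b\\ b^\sigma&c\end{pmatrix}:\ a,c\in\ZZ,\ b\in\cO,\ \det M=N\Bigr\}\]
of integer points of a quadric.

\begin{cor}\label{cor:quadric}
Let $\Gamma\subset\SL_2(\cO)$ be a non-arithmetic lattice in $\SL_2(\RR)$ with a modular embedding. If $-N$ is not a norm from $K$, then $\Gamma$ has finitely many orbits on $\mathcal{Q}_N$.
\end{cor}

By \cite{Mo} this applies, up to conjugation and finite index, to the Veech group of every Teichm\"uller curve with quadratic trace field.

In genus two the class numbers can be evaluated. For a non-square discriminant $D$, let $\Lambda_D=\PSL(\cO_D^\vee\oplus\cO_D)$ be the Hilbert modular group. It is isomorphic to $\PSL_2(\cO_D)$. The Weierstrass curve $W_D\subset\Lambda_D\backslash\HH^2$ is a union of one or two Teichm\"uller curves (\cite{Mc03}, \cite{Mc05}), whose Veech groups we denote by $\Gamma_i\subset\Lambda_D$.

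\begin{theorem}\label{thm:WD}
For every cocompact diagonal subgroup $\Delta\subset\Lambda_D$,
\[\sum_ih(\Gamma_i,\Delta)=\begin{cases}6\,|\chi(\Delta)|&\text{if $\psi$ is holomorphic,}\\ 3\,|\chi(\Delta)|&\text{if $\psi$ is antiholomorphic,}\end{cases}\]
where $\chi$ is the orbifold Euler characteristic.
\end{theorem}

The answer does not involve $D$. The two constants are in the ratio $(1+\lambda):(1-\lambda)$, where $\lambda=1/3$ is the second Lyapunov exponent of $W_D$.

\medskip
\paragraph{\textbf{Factorizations}}
A small group $\Delta$ forces the number of double cosets to be very small. For the discriminants in the next statement $W_D$ is connected, and we write $\Gamma_D$ for its Veech group.

\begin{cor}\label{cor:factor}
\begin{itemize}
\item[i)] Let $D=6y^2-1$ with $y$ odd. Then $\Lambda_D$ contains a Fuchsian group $\Delta$ of signature $(0;2,2,3,3)$ such that $\Gamma_D\backslash\Lambda_D/\Delta$ has at most two elements.
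\item[ii)] The group $\Lambda_{24}\cong\PSL_2(\ZZ[\sqrt6])$ contains a Fuchsian group $\Delta$ of the same signature such that every element of $\Lambda_{24}$ can be written in exactly one way as $\gamma\delta$ with $\gamma\in\Gamma_{24}$ and $\delta\in\Delta$.
\end{itemize}
\end{cor}

The case $D=5$ of i) concerns the Hecke triangle group of type $(2,5,\infty)$. In ii) the Euler characteristics of $\Lambda_{24}$, $\Gamma_{24}$ and $\Delta$ are $1$, $-9/2$ and $-1/3$. Thus
\[\chi(\Lambda_{24})=(1-\lambda)\,\chi(\Gamma_{24})\,\chi(\Delta),\]
and the Lyapunov exponent measures the failure of multiplicativity.

\medskip
\paragraph{\textbf{Ball quotients of dimension two and three}}
For $n\geq2$ strictness is a real condition. We verify it by computing Hodge bundles in the intersection ring, following the method of \cite{KM}. Let $\zeta=e^{\pi i/6}$. The Galois automorphism $\zeta\mapsto\zeta^5$ makes $\PU(1,n;\ZZ[\zeta])$ an irreducible lattice in $G\times G$. Let $\Pi_3\subset\PU(1,3)$ be the lattice $\mathcal{C}(G_{29},3)$ of \cite{CHL}, shown to be non-arithmetic by Deraux \cite{De}. Let $\Pi_2\subset\PU(1,2)$ be the non-arithmetic lattice that it induces on a mirror \cite{Yu}.

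\begin{theorem}\label{thm:balls}
For $n=2,3$ the group $\Lambda=\PU(1,n;\ZZ[\zeta])$ is a finite union of double cosets $\Gamma g\Delta$ with finite intersections $\Gamma\cap g\Delta g^{-1}$. Here $\Gamma$ is conjugate to a subgroup of finite index in $\Pi_n$, and $\Delta$ is as follows.
\begin{itemize}
\item[i)] For $n=2$, it is Galois conjugate to a subgroup of finite index in the cocompact non-arithmetic Deligne--Mostow lattice of type $(12;3,3,3,7,8)$.
\item[ii)] For $n=3$, it is a cocompact arithmetic lattice of $\PU(1,3)$, embedded diagonally.
\end{itemize}
\end{theorem}

In i) both factors are Zariski dense in $G\times G$. The computation also yields the primitive Lyapunov spectra of $\Pi_2$ and $\Pi_3$, see Corollary~\ref{cor:lyap}.

\medskip
\paragraph{\textbf{Earlier work}}
The Schwarz--Pick lemma was applied to modular embeddings by Schmutz Schaller and Wolfart \cite{SW}. The closest precedent for Theorem~\ref{thm:main} comes from anti-de Sitter geometry. A uniformly contracting equivariant map $\varphi$ gives a proper action of $\Gamma$ on $\PSL_2(\RR)$ (Salein \cite{Sa}), and sending $g$ to the fixed point of $g^{-1}\circ\varphi$ fibers the quotient over $\Gamma\backslash\HH$ (Gu\'eritaud and Kassel \cite{GK}). The use of fixed points is taken from there. If $n=1$, $\Gamma$ is cocompact and $\Delta$ is diagonal, then Theorem~\ref{thm:main} follows quickly from those results. Factors of the form $1\pm\lambda$ also occur in Tholozan's volume formula for these quotients \cite{Th}. In all our applications $\Gamma$ has cusps and the contraction is not uniform. Discreteness of $\Lambda$ replaces uniformity.

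Exact factorizations are familiar for lattices in products of trees \cite{BM}. We know of no earlier example for an irreducible lattice in a product of real Lie groups with a Zariski dense factor of infinite index.

\medskip
\paragraph{\textbf{Structure of the paper}}
Section~\ref{sec:back} collects standard facts about the ball. Theorem~\ref{thm:main} and a criterion for strictness are proved in Section~\ref{sec:general}. Section~\ref{sec:teich} treats Teichm\"uller curves, and Section~\ref{sec:balls} treats the lattices $\Pi_2$ and $\Pi_3$.

\section{Background}\label{sec:back}

\subsection{The Schwarz lemma}\label{sec:schwarz}
Let $d$ be the invariant distance on $\BB^n$, and put $\ell(g)=\inf_zd(z,gz)$. On $\BB^n\times\BB^n$ we use the maximum of the two distances.

A holomorphic or antiholomorphic map $\varphi:\BB^n\to\BB^n$ does not increase distances. If it preserves the distance between two distinct points, or the length of a non-zero tangent vector, then it is an isometry on the complex geodesic that they determine.

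In particular $\varphi\circ g=g'\circ\varphi$ implies $\ell(g')\leq\ell(g)$. If $\ell(g')=\ell(g)>0$, then for $z$ on the axis of $g$ we have
\[\ell(g')\leq d(\varphi(z),\varphi(gz))\leq d(z,gz)=\ell(g),\]
so $\varphi$ is an isometry on the complex geodesic containing this axis. For $n=1$ it follows that a horizontal group is strict unless $\varphi$ is an isometry.

\subsection{Ball quotients}\label{sec:quotients}
Let $\Gamma\subset G$ be a lattice. By Selberg's lemma it has a torsion-free subgroup of finite index. Since the volume is finite, for each $\varepsilon>0$ the \emph{thick part}
\[\{z:\ d(z,\gamma z)\geq\varepsilon\ \text{ for all }\gamma\in\Gamma\text{ of infinite order}\}\]
is compact modulo $\Gamma$. Adding finitely many cusps to $\Gamma\backslash\BB^n$ gives a normal projective variety, the minimal compactification.

We apply Ratner's theorem \cite{Ra} to the subgroup $\SU(1,1)$ in the following form. Every complex geodesic $C\subset\BB^n$ lies in a totally geodesic complex subball $\BB'$ whose image in $\Gamma\backslash\BB^n$ is properly immersed of finite volume, and such that the unit tangent vectors of $C$ are dense, modulo $\Gamma$, among those of $\BB'$.

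\section{Class numbers: Generalities}\label{sec:general}

In the first two subsections, $\Gamma$ and $\Delta$ are as in Theorem~\ref{thm:main} and $\Phi=\psi\circ\varphi$. The points of $X\cap Y$ correspond to the fixed points of $\Phi$.

\subsection{Properness}

\begin{lemma}\label{le:thick}
For every compact set $K\subset\BB^n\times\BB^n$ there is a compact set $K'\subset X$ with $X\cap\Lambda K\subset\Gamma K'$.
\end{lemma}

\begin{proof}
Only finitely many elements of $\Lambda$ move some point of $K$ by at most $1$, and those of infinite order have no fixed point. Hence there is $\varepsilon>0$ such that every element of infinite order moves every point of $K$ by at least $\varepsilon$. By conjugation the same holds on $\Lambda K$.

An element $\gamma\in\Gamma$ moves $(z,\varphi(z))$ by exactly $d(z,\gamma_1z)$, since $\varphi$ does not increase distances. Thus $X\cap\Lambda K$ lies over a thick part for $\Gamma$.
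\end{proof}

\begin{lemma}\label{le:finite}
The group $\Gamma\cap\Delta$ is finite.
\end{lemma}

\begin{proof}
Suppose that $\gamma\in\Gamma\cap\Delta$ has infinite order. Since $\Delta$ is cocompact, $\ell(\gamma_2)>0$. The map $\varphi$ gives $\ell(\gamma_2)\leq\ell(\gamma_1)$, and $\psi$ gives the opposite inequality. This contradicts strictness. So $\Gamma\cap\Delta$ is a torsion subgroup of a virtually torsion-free group, and hence finite.
\end{proof}

\begin{lemma}\label{le:proper}
The function $z\mapsto d(z,\Phi(z))$ is proper on $\BB^n$.
\end{lemma}

\begin{proof}
Fix $R>0$. Choose a compact set $K$ such that $\Delta K$ contains the closed $R$-neighborhood of $Y$, and let $K'$ be given by Lemma~\ref{le:thick}. If $d(z,\Phi(z))\leq R$, then $p=(z,\varphi(z))$ is within $R$ of the point $(\Phi(z),\varphi(z))$ of $Y$. Therefore
\[p=\gamma k'=\delta k\qquad\text{with}\quad\gamma\in\Gamma,\ \delta\in\Delta,\ k'\in K',\ k\in K.\]
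The element $\delta^{-1}\gamma$ lies in the finite set $\{g\in\Lambda:gK'\cap K\neq\emptyset\}$. If two pairs $(\gamma,\delta)$ and $(\gamma',\delta')$ give the same element of this set, then
\[\gamma'\gamma^{-1}=\delta'\delta^{-1}\in\Gamma\cap\Delta.\]
By Lemma~\ref{le:finite} only finitely many $\gamma$ can occur. So $p$ stays in a compact set.
\end{proof}

\subsection{Fixed points}
The existence part of the next lemma is the usual approximation of a non-expanding map by contractions.

\begin{lemma}\label{le:fix}
The map $\Phi$ has exactly one fixed point $z_0$, and the real determinant $\det(1-d\Phi_{z_0})$ is positive.
\end{lemma}

\begin{proof}
Fix $o\in\BB^n$. For $0<s<1$, let $r_s(z)$ be the point of the segment $[o,z]$ at distance $s\,d(o,z)$ from $o$. Since the curvature is non-positive, $r_s$ is $s$-Lipschitz. So $r_s\circ\Phi$ has a fixed point $z_s$. This point lies on $[o,\Phi(z_s)]$, whence
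\[d(z_s,\Phi(z_s))=d(o,\Phi(z_s))-d(o,z_s)\leq d(o,\Phi(o)).\]
By Lemma~\ref{le:proper} the points $z_s$ stay in a compact set. We also have $d(z_s,\Phi(z_s))=(1-s)\,d(o,\Phi(z_s))$. Hence any limit point $z_0$ for $s\to1$ is fixed by $\Phi$.

The map $\Phi$ is holomorphic or antiholomorphic. Suppose that it fixes a second point or a non-zero tangent vector at $z_0$. By Section~\ref{sec:schwarz} it is then an isometry on the corresponding complex geodesic, and so it fixes a complete real geodesic pointwise. This contradicts Lemma~\ref{le:proper}. Thus $z_0$ is unique and $1$ is not an eigenvalue of $d\Phi_{z_0}$. All eigenvalues have absolute value at most $1$, so the determinant is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $g\in\Lambda$ the group $g\Delta g^{-1}$ is again vertical and cocompact, with map $g_1\psi g_2^{-1}$ and graph $gY$. So i) and ii) follow from Lemmas~\ref{le:fix} and~\ref{le:finite}.

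For iii), choose a compact set $K$ with $Y=\Delta K$, and let $K'$ be given by Lemma~\ref{le:thick}. Let $g\in\Lambda$. By i) there is a point in $X\cap gY$. It can be written both as $\gamma k'$ and as $g\delta k$, with $\gamma\in\Gamma$, $\delta\in\Delta$, $k'\in K'$ and $k\in K$. Hence $\gamma^{-1}g\delta$ belongs to the finite set of elements of $\Lambda$ that move a point of $K$ into $K'$.
\end{proof}

\subsection{A criterion for strictness}
Let $\omega$ be the K\"ahler form of $\BB^n$.

\begin{prop}\label{prop:strict}
Let $\Gamma$ be horizontal, with $\varphi$ holomorphic. Suppose that
\[\int_Z\varphi^*\omega<\int_Z\omega\]
for every irreducible algebraic curve $Z\subset\Gamma\backslash\BB^n$. Then $\Gamma$ is strict.
\end{prop}

\begin{proof}
Otherwise $\varphi$ is an isometry on a complex geodesic $C$, by Section~\ref{sec:schwarz}. The set of unit vectors whose length is preserved by $d\varphi$ is closed and $\Gamma$-invariant. By Section~\ref{sec:quotients}, $\varphi$ is therefore an isometry on a subball $\BB'$ whose image is a closed analytic subvariety of positive dimension. By the theorems of Remmert--Stein and Chow, the closure of this image in the minimal compactification is algebraic. Any curve in it violates the hypothesis.
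\end{proof}

\section{Teichm\"uller curves}\label{sec:teich}

In this section $n=1$, and we use the upper half plane $\HH$.

\subsection{Integer points on quadrics}

\begin{proof}[Proof of Corollary~\ref{cor:quadric}]
The map $\varphi$ is not an isometry. Otherwise the squares of all traces would be rational, and $\Gamma$ would be arithmetic. So $\Gamma$ is strict.

By \cite{BHC} the group $\SL_2(\cO)$ has finitely many orbits on $\mathcal{Q}_N$. The stabilizer $\Delta$ of $M\in\mathcal{Q}_N$ is an arithmetic subgroup of the special unitary group of $M$ with respect to $K/\QQ$. This is a $\QQ$-form of $\SL_2$ that splits over $\RR$. It is anisotropic because $-\det M$ is not a norm, so $\Delta$ is cocompact.

For $\delta\in\Delta$ we have $\delta^\sigma=(M^{-1}\delta^{-1}M)^T$, which is the conjugate of $\delta$ by a fixed real matrix. Hence $\Delta$ is diagonal. By Theorem~\ref{thm:main}~iii), the $\SL_2(\cO)$-orbit of $M$ splits into finitely many $\Gamma$-orbits.
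\end{proof}

\begin{remark}
Cocompactness of $\Delta$ cannot be dropped. Let $\Delta=\PSL_2(\ZZ)$, and suppose that $\Gamma\subset\PSL_2(\cO)$ has a cusp at $\infty$. Then $\operatorname{Im}\varphi(z)\geq c\operatorname{Im}z$ for some $c>0$ (\cite[\S1]{MZ}). For a unit $\epsilon>1$ and $g=\diag(\epsilon^k,\epsilon^{-k})$, the map $\Phi$ associated with $gY$ is $\epsilon^{4k}\varphi$. The number $\inf_zd(z,\Phi(z))$ depends only on $\Gamma g\Delta$, and it tends to infinity with $k$.
\end{remark}

\subsection{The class number formula in genus two}
We use the following known facts.
\begin{itemize}
\item[a)] The preimage of $W_D$ in $\HH^2$ is a union of graphs $w=\varphi(z)$ of holomorphic maps that are not isometries. The stabilizer of such a graph in $\Lambda_D$ is the Veech group of the corresponding component (\cite{Mc03}, \cite{MZ}).
\item[b)] This preimage is the divisor of a Hilbert modular form $\Theta$ of weight $(3,9)$ \cite{MZ}. The zeros are simple, since $\chi(W_D)=-\frac92\chi(\Lambda_D)$ by \cite{Ba}.
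\item[c)] The curve $W_D$ is connected if $D\not\equiv1\bmod8$ \cite{Mc05}. Its orbifold points have order $2$ if $D>8$, and orders $2$ and $5$ if $D=5$ \cite{Mu}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:WD}]
Both sides are multiplied by the index when $\Delta$ is replaced by a subgroup of finite index. So we may assume that $\Delta$ is torsion-free. By a) and Theorem~\ref{thm:main}~ii), the group $\Delta$ acts freely on the set of graphs over $W_D$, and the left hand side is the number of orbits.

By Theorem~\ref{thm:main}~i), each of these graphs meets $Y$ once, with intersection number $+1$. By b), the left hand side is thus the number of zeros of $\Theta$ on the closed oriented surface $\Delta\backslash Y$, counted with indices. This is the degree on $\Delta\backslash Y$ of the bundle of modular forms of weight $(3,9)$.

The first Chern class of that bundle is $\frac32c_1(K_1)+\frac92c_1(K_2)$, where $K_1$ and $K_2$ are the cotangent bundles of the two factors. Since $Y$ is oriented by $w$, we have $\deg K_2=|\chi(\Delta)|$ and $\deg K_1=\pm|\chi(\Delta)|$. The sign is $+$ if $\psi$ is holomorphic and $-$ otherwise. The degree is therefore $\frac12(9\pm3)|\chi(\Delta)|$.
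\end{proof}

\subsection{The quaternion algebra of discriminant six}
Let $B$ be the algebra over $\QQ$ with $i^2=-1$, $j^2=3$ and $ij=-ji$. Put
\[\mu=j+ij,\qquad\nu=j-ij.\]
Then $\mu^2=\nu^2=6$, and $i,\mu,\nu$ anticommute in pairs. The following facts are classical, see \cite{Vo}.

The lattice $\cR$ with basis $1,i,j,\frac12(1+i+\nu)$ is a maximal order. Its different is generated, on either side, by any element of reduced norm $\pm6$. The elements of norm $1$ define a Fuchsian group $\Delta_0$ of signature $(0;2,2,3,3)$. Together with the elements of norm $6$, they define a group $\Delta_1\supset\Delta_0$ of signature $(0;2,2,2,3)$. Thus $\chi(\Delta_0)=-1/3$ and $\chi(\Delta_1)=-1/6$.

\begin{lemma}\label{le:embed}
If $D=6y^2-1$ with $y$ odd, then $\Delta_0$ embeds in $\Lambda_D$ as a diagonal subgroup with $\psi$ antiholomorphic. For $D=24$ the same is true of $\Delta_1$.
\end{lemma}

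\begin{proof}
The form $\langle a,b\rangle=\tr(a\mu^{-1}\bar b)$ on $\cR$ is alternating because $\tr\mu=0$. It is unimodular because $\mu$ generates the different. Put
\[\tau=\tfrac12(y+i+y\nu)\quad\text{if }D=6y^2-1,\qquad\qquad\tau=\nu\quad\text{if }D=24.\]
In both cases $\tau$ lies in $\cR$, is primitive in $\cR/\ZZ$, and has discriminant $D$. Hence $\QQ(\tau)\cap\cR\cong\cO_D$. The relation $\tau\mu^{-1}=\mu^{-1}\bar\tau$ shows that right multiplication by $\tau$ is self-adjoint.

A unimodular symplectic lattice of rank four with a proper self-adjoint action of $\cO_D$ is isomorphic to $\cO_D^\vee\oplus\cO_D$ (\cite[\S4]{Mc07}). So $\Lambda_D$ is the group of symplectic automorphisms of $\cR$ commuting with $\tau$, modulo $\pm1$. The two factors of $\HH^2$ parametrize the positive complex structures on the eigenspaces $V_1,V_2\subset\cR\otimes\RR$ of $\tau$.

Left multiplication by elements of norm $1$ embeds $\Delta_0$ in $\Lambda_D$. If $D=24$, we let an element $u$ of norm $6$ act by $a\mapsto ua\nu^{-1}$. This map preserves $\cR$ since $u\cR=\cR\nu$. It commutes with $\tau$, and it multiplies the form by $6\nu^{-2}=1$. This embeds $\Delta_1$. On each $V_k$ the resulting projective action is the standard Fuchsian one.

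Finally, right multiplication by $\mu$ exchanges $V_1$ and $V_2$ and intertwines the two projective actions. It satisfies $\langle a\mu,b\mu\rangle=-6\langle a,b\rangle$. So the two actions are conjugate by a matrix of negative determinant, that is, by an antiholomorphic isometry of $\HH$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
In i) we have $D\equiv5\bmod8$, so $W_D$ is connected. Theorem~\ref{thm:WD} and Lemma~\ref{le:embed} give $h(\Gamma_D,\Delta_0)=1$. Finite subgroups of $\Delta_0$ have order at most $3$, and $\Gamma_D$ has no element of order $3$ by c). So each double coset contributes at least $1/2$, and there are at most two.

In ii) we get $h(\Gamma_{24},\Delta_1)=1/2$ in the same way. Finite subgroups of $\Gamma_{24}$ have order at most $2$. Hence there is a single double coset,
\[\Lambda_{24}=\Gamma_{24}\Delta_1\qquad\text{and}\qquad\Gamma_{24}\cap\Delta_1=\{1,s\}\]
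for an involution $s$. In the presentation
\[\Delta_1=\langle a,b,c,e\mid a^2=b^2=c^2=e^3=abce=1\rangle,\]
the element $s$ is conjugate to one of $a,b,c$. Send that generator and one more of the three to $-1$, and the remaining two generators to $+1$. This defines a character of $\Delta_1$. Its kernel $\Delta$ has signature $(0;2,2,3,3)$ and does not contain $s$. Therefore $\Delta_1=\Delta\cup s\Delta$, and so $\Lambda_{24}=\Gamma_{24}\Delta$ with $\Gamma_{24}\cap\Delta=\{1\}$.
\end{proof}

\section{Ball quotients of dimension two and three}\label{sec:balls}

\subsection{The lattices and their compactification}
We use the following description of $\Pi_3$ and $\Pi_2$. It goes back to \cite{CHL} and \cite{De}, and all the data can be found in \cite[\S\S3--5]{Yu}. Let $\sigma$ be an automorphism of $\QQ(\zeta)$ that sends $\sqrt3$ to $-\sqrt3$.
\begin{itemize}
\item[a)] The lattice $\Pi_3$ is generated by complex reflections with entries in $\ZZ[\zeta]$. They preserve a hermitian form over $\QQ(\zeta)$ of determinant $-(2+\sqrt3)/9$. The $\sigma$-conjugates of this form and of its restriction to a mirror are indefinite. Three of the reflections generate an irreducible finite reflection group of rank three and order $648$.
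\item[b)] The finite reflection group $G_{29}$ has $40$ mirrors in $\PP^3$, which form one orbit. It has an orbit of $20$ points, each lying on $12$ mirrors. Let $P$ be the blowup at these points, $H$ the hyperplane class, and $E$ the sum of the exceptional divisors. The minimal compactification of $\Pi_3\backslash\BB^3$ is $P/G_{29}$. The orbifold canonical class pulls back to $\frac43(7H-E)$. The exceptional divisors are mirrors of $\Pi_3$, with cone angle $2\pi/3$.
\item[c)] The strict transform $S\subset P$ of a mirror is a finite cover of the compactified quotient of $\Pi_2$. It is a plane blown up at $(0:1:\pm i)$, $(1:0:\pm i)$ and $(1:\pm i:0)$.
\item[d)] The strict transform $Z_1\subset S$ of the line $\{(0:*:*)\}$ is an intersection of mirrors. The induced hyperbolic metric on $Z_1$ has four cusps, at $(0:1:0)$, $(0:0:1)$ and $(0:1:\pm1)$. Its only cone points are the two points on $E$, with angle $2\pi/3$.
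\item[e)] On an exceptional curve $Z_2\subset S$, the induced metric has four cone points of angle $\pi$ and one of angle $2\pi/3$. It is invariant under a rotation of order four.
\end{itemize}

\begin{lemma}\label{le:modemb}
For one of the two choices of $\sigma$ there is a holomorphic map $\varphi:\BB^3\to\BB^3$ with $\varphi\circ\gamma=\gamma^\sigma\circ\varphi$ for all $\gamma\in\Pi_3$.
\end{lemma}

\begin{proof}
For a torsion-free lattice in $\PU(1,n)$ with $n\geq2$, every Galois conjugate of the adjoint local system underlies a polarized variation of Hodge structures of weight zero \cite{BU}. We apply this to a normal subgroup of finite index in $\Pi_3$. The local system is irreducible, so the variation is unique \cite[Proposition~1.13]{Del}. Hence it is equivariant under all of $\Pi_3$.

The Hodge structure at a point is given by a circle in the conjugate projective unitary group, and the centralizer of this circle is compact. At a point fixed by the finite group in a), the circle commutes with the $\sigma$-conjugate of that group. Its eigenspaces therefore have dimensions one and three. The conjugate form is definite on each of them and indefinite in total. Thus the period domain is $\BB^3$, with one of its two invariant complex structures. Composing $\sigma$ with complex conjugation exchanges these two.
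\end{proof}

\subsection{The Hodge bundles}
Consider the line bundles on $\BB^3$ whose fibers at $z$ are the lines represented by $z$ and by $\varphi(z)$. Their curvature forms are $\omega$ and $\varphi^*\omega$, up to a common factor.

Near a cusp with isotropic vector $v$, the two bundles are trivialized by pairing with $v$ and with $v^\sigma$. So they extend to $\QQ$-line bundles on the minimal compactification. On a toroidal compactification of a neat cover these extensions become the Deligne extensions. Hence their degrees on curves are given by the curvature integrals (\cite{Sch}, see also \cite[\S3]{KM}). Let $L$ and $A$ be their classes on $P$. The orbifold canonical class is $4L$, so by b)
\[L=\tfrac13(7H-E).\]

\begin{prop}\label{prop:A}
We have $A=\frac13H$.
\end{prop}

\begin{proof}
The class $A$ is invariant under $G_{29}$, so $A=aH-bE$ for some $a,b\in\QQ$. We evaluate it on $Z_1$ and $Z_2$.

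Each of these curves is covered by a complex geodesic $C$. This geodesic is defined by a two-dimensional subspace $W$, the common fixed space of two reflections in $\Pi_3$. The conjugate reflections fix $\varphi(C)$ pointwise. Their common fixed locus in $\PP^3$ consists of $\PP(W^\sigma)$ and finitely many points. So either $\varphi$ is constant on $C$, or $W^\sigma$ is indefinite and $\varphi(C)\subset\PP(W^\sigma)$.

By e), the Fuchsian group of $Z_2$ is commensurable with the triangle group $(2,4,12)$. The Galois conjugate triangle has angles $\pi/2,\pi/4,5\pi/12$ and is spherical. Hence $W^\sigma$ is definite and $\varphi$ is constant on $C$. This gives $b=A\cdot Z_2=0$.

The six points in d) are the vertices of an octahedron, and the two cone points are opposite. The metric on $Z_1$ is therefore invariant under a dihedral group of order eight, and its Fuchsian group is commensurable with the triangle group $(2,12,\infty)$. The Galois conjugate triangle has angles $\pi/2,5\pi/12,0$. It is hyperbolic, so the conjugate group has no fixed point and $\varphi$ is not constant on $C$.

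Thus $\varphi|_C$ is a modular embedding for this Fuchsian group. The ratio $\int\varphi^*\omega/\int\omega$ is its Lyapunov exponent, which is a commensurability invariant \cite{KM}. For the triangle group itself, the modular embedding maps one triangle onto the other \cite{CW}. Comparing areas, we get
\[\frac{A\cdot Z_1}{L\cdot Z_1}=\frac{1-\frac12-\frac5{12}}{1-\frac12-\frac1{12}}=\frac15.\]
Since $L\cdot Z_1=\frac13(7-2)=\frac53$, we obtain $a=A\cdot Z_1=\frac13$.
\end{proof}

In particular $\varphi$ is not constant on a mirror over $S$. So it maps this mirror into the conjugate mirror, and the restriction is a modular embedding for $\Pi_2$.

\begin{cor}\label{cor:lyap}
The distinct non-negative primitive Lyapunov exponents are $1,\frac7{43},0$ for $\Pi_2$, and $1,\frac{49}{323},0$ for $\Pi_3$.
\end{cor}

\begin{proof}
By \cite[Theorem~1.1]{KM}, the positive exponent of the conjugate local system is $A\cdot L^{n-1}/L^n$. On $S$ this equals $7/(7^2-6)$, and on $P$ it equals $7^2/(7^3-20)$.
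\end{proof}

\begin{cor}\label{cor:strict}
The lattices $\Pi_3$ and $\Pi_2$ are strict.
\end{cor}

\begin{proof}
We have $L-A=\frac13(6H-E)$. By Proposition~\ref{prop:strict}, for $\Pi_3$ it suffices to show that $E\cdot Z<6H\cdot Z$ for every irreducible curve $Z\subset P$.

If $Z\subset E$, then $E\cdot Z<0=H\cdot Z$. Otherwise put $m=H\cdot Z>0$. If $Z$ lies on the strict transform of no mirror, then $(40H-12E)\cdot Z\geq0$, and so $E\cdot Z\leq\frac{10}3m$.

If $Z\subset S$, then $E\cdot Z$ is the sum of the multiplicities of an irreducible plane curve of degree $m$ at the six points in c). Each multiplicity is at most $m$, with equality only for a line. The six points are not collinear, so $E\cdot Z<6m$.

Every element of $\Pi_2$ is induced by an element of $\Pi_3$ with the same two translation lengths. Hence $\Pi_2$ is strict as well.
\end{proof}

\subsection{The complementary groups}

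\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Let $F=\QQ(\sqrt3)$. By Landherr's theorem, hermitian forms for $\QQ(\zeta)/F$ are classified by their rank, their signatures and their determinant modulo norms. So any two forms of rank three that are indefinite at both real places are similar. The form of rank four in a) is similar to $\diag(1,-1,-1,-1)$, because $2+\sqrt3$ is the norm of $1+\zeta$.

The groups $\Pi_n$ preserve $\ZZ[\zeta]$-lattices. Hence, after conjugation, a subgroup $\Gamma$ of finite index in $\Pi_n$ lies in $\Lambda$. It is horizontal by Lemma~\ref{le:modemb} and strict by Corollary~\ref{cor:strict}. By Theorem~\ref{thm:main} it remains to find a cocompact vertical subgroup of the stated type.

Let $n=2$. The Deligne--Mostow lattice of type $(12;3,3,3,7,8)$ is the first example in the tables of \cite{KM}. It is cocompact and has a modular embedding. It preserves a hermitian $\ZZ[\zeta]$-lattice of rank three that is indefinite at both places. Apply $\sigma$ to this group and to its form, and identify the conjugate form with the standard one by a similitude. A subgroup of finite index then lies in $\Lambda$. Its second projection is conjugate to a subgroup of finite index in the original lattice, so it is vertical and cocompact.

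Let $n=3$, and let $\mathbf{U}$ be the projective unitary group over $\QQ$ of $\diag(1,-1,-1,-1)$ with respect to $\QQ(i)/\QQ$. Then $\Lambda$ is an arithmetic subgroup of $\mathbf{U}(F)$. For $k=\QQ$ and for $k=F$, the map
\[H^1(k,\mathbf{U})\to\bigoplus_vH^1(k_v,\mathbf{U})\]
is injective by the Hasse principle. Its image is the kernel of a sum of local invariants with values in $\ZZ/2$ \cite[\S2]{Ko}. At a finite place that splits in $k(i)$, the local invariant is the reduction map $H^1(k_v,\PGL_4)=\ZZ/4\to\ZZ/2$.

The prime $5$ splits in $\QQ(i)$. So there is an inner form $\mathbf{U}'$ over $\QQ$ whose class is $2\in\ZZ/4$ at $5$ and trivial at all other places. Thus $\mathbf{U}'(\RR)=\PU(1,3)$, and $\mathbf{U}'(\QQ_5)$ is $\PGL_2$ of the quaternion division algebra.

In the geometric representation of dimension four, a proper parabolic subgroup of $\mathbf{U}'$ defined over $\RR$ is the stabilizer of a line and a hyperplane. One defined over $\QQ_5$ is the stabilizer of a two-dimensional subspace. Hence none is defined over $\QQ$, and $\mathbf{U}'$ is anisotropic.

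The prime $5$ is inert in $F$, so the class of $\mathbf{U}'$ becomes trivial at every place of $F$. Therefore $\mathbf{U}'\cong\mathbf{U}$ over $F$. The group $\Delta=\mathbf{U}'(\QQ)\cap\Lambda$ is an arithmetic subgroup of $\mathbf{U}'$. It is cocompact and diagonal, as required.
\end{proof}

\end{document}
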